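\documentclass[runningheads,envcountsame]{llncs}
\usepackage{amssymb,amsmath}
\newcommand{\hv}{\mathrm{hv}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{The maximum weight stable set problem in
$(F,\mbox{bull})$-free graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\titlerunning{MWSS in $(F,\mbox{bull})$-free graphs}
\institute{}
\maketitle

\begin{abstract}
Let $F$ be any graph whose components are paths and subdivided claws.
We show that a maximum weight stable set of an $(F,\mbox{bull})$-free
graph can be found in polynomial time.  For every other $F$ the problem
is known to be NP-hard.  The same method gives, for every $t$ and every
split graph $H$, a polynomial-time algorithm for $(P_t,H)$-free graphs,
and hence for $P_t$-free graphs of bounded clique number.  For all
$P_t$-free graphs it gives running time $n^{O(\log n)}$.

\medskip

{\it Keywords}: Stability, $P_t$-free, subdivided claw, bull-free,
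polynomial time, algorithm
\end{abstract}

\section{Introduction}

A set of vertices of a graph is \emph{stable} if it spans no edge.
Given a graph $G$ with weights $w:V(G)\to\mathbb{N}$, the {\sc maximum
weight stable set problem} (MWSS) asks for a stable set of largest
total weight.  We say that $G$ \emph{contains} a graph $F$ if some
induced subgraph of $G$ is isomorphic to $F$, and that $G$ is
\emph{$(F_1,\ldots,F_r)$-free} if it contains none of
$F_1,\ldots,F_r$.  The path on $t$ vertices is $P_t$.  The
\emph{subdivided claw} $S_{a,b,c}$ consists of three paths, with $a$,
$b$ and $c$ edges, that share one end.  Following \cite{MP6}, a graph
is \emph{special} if each of its components is a path or a subdivided
claw.

MWSS is NP-hard in $F$-free graphs when $F$ is not special \cite{Alex}.
When $F$ is special it can be solved in quasi-polynomial time
\cite{GL,GLMPPR}; for $F=P_t$ the bound is $n^{O(\log^2 n)}$
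\cite{PPR}.  Polynomial algorithms are known for few graphs $F$, the
longest path among them being $P_6$ \cite{GKPP}.  More is known when a
second graph is excluded.  The \emph{bull} is a triangle with pendant
edges at two of its vertices.  Maffray and Pastor solved MWSS in
polynomial time in $(P_6,\mbox{bull})$-free graphs \cite{MP6}, and then
in $(P_7,\mbox{bull})$-free and $(S_{1,2,3},\mbox{bull})$-free graphs
\cite{MP7}.  Other polynomial cases are
$(S_{1,2,4},\mbox{triangle})$-free graphs \cite{BM}, $P_7$-free graphs
of bounded clique number \cite{CCKPR}, and $(F,K_{s,s})$-free graphs
for every special $F$ and every $s$ \cite{CR}.  To our knowledge, even
the case of $(P_8,\mbox{triangle})$-free graphs was open.  We settle
the bull-free case for every $F$.

\begin{theorem}\label{thm:bull}
If $F$ is special, then MWSS can be solved in polynomial time in
$(F,\mbox{bull})$-free graphs.  Otherwise it is NP-hard in that class.
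\end{theorem}

The hardness is classical \cite{Alex,Pol}.  The problem is NP-hard in
cubic graphs, and subdividing an edge twice raises the stability number
by one.  Subdividing every edge $2|V(F)|$ times yields a triangle-free
graph whose induced subgraphs on $|V(F)|$ vertices are all special.

The algorithm comes from a more general result.  A graph is
\emph{split} if its vertex-set is the union of a clique and a stable
set.

\begin{theorem}\label{thm:main}
Let $F$ be a special graph and let $F'$ be the line graph of a special
graph.
\begin{itemize}
\item[(a)] For every split graph $H$, MWSS can be solved in polynomial
time in $(F,F',H)$-free graphs.
\item[(b)] MWSS can be solved in time $n^{O(\log n)}$ in $(F,F')$-free
graphs on $n$ vertices.
\end{itemize}
\end{theorem}

The bull is split and is the line graph of $S_{1,2,2}$, so
$F'=H=\mbox{bull}$ gives Theorem~\ref{thm:bull}.  Taking $F=F'=P_t$
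gives the following.

\begin{corollary}
For every $t$ and every split graph $H$ (for instance a complete
graph), MWSS can be solved in polynomial time in $(P_t,H)$-free graphs.
It can be solved in time $n^{O(\log n)}$ in $P_t$-free graphs.
\end{corollary}

Here is the plan.  We consider sets of vertices that have a short
description, and we run a dynamic program over the components left by
deleting such a set.  This is a variant of the container method of
\cite{ACPRS}.  Deleted sets normally accumulate along a recursion.  We
avoid this by letting a subproblem be solved through a \emph{larger}
one whose boundary is simpler.  If the program fails, its unsolved
subproblems form an escape strategy in a cops-and-robber game, similar
to that of \cite{ST}.  From this strategy we build a long nested
sequence of subproblems with complicated boundaries.  An argument in
the spirit of Gy\'arf\'as's path argument \cite{Gy} then produces a
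long subdivided claw or its line graph.

\medskip

We now fix the notation.  For $X\subseteq V(G)$, let $N(X)$ be the set
of vertices outside $X$ with a neighbor in $X$, and let
$N[X]=X\cup N(X)$.  A set or vertex \emph{touches} $X$ if it meets
$N[X]$.  We identify a set of vertices with the subgraph it induces.
Put $S_t=S_{t,t,t}$, and let $T_t$ be a triangle with a pendant path of
$t$ further vertices at each corner.  Fix $t$ so that the disjoint
union of $t$ copies of $S_t$ contains $F$, and that of $t$ copies of
$T_t$ contains $F'$.

We prove both parts of Theorem~\ref{thm:main} together.  From now on
$G$ has at most $n$ vertices, where $n\ge2$.  In \emph{case (a)}, $G$
is $(F,F',H)$-free and $\rho=1$.  In \emph{case (b)}, $G$ is
$(F,F')$-free and $\rho=\log_2 n$.  Constants in $O(\cdot)$ depend only
on the excluded graphs and on parameters declared to be fixed.

For a sequence $Z$ of vertices, with repetitions allowed, and an
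integer $q$ with $1\le q\le|Z|$, let $\Theta(Z,q)$ be the set of
vertices adjacent to at least $q$ terms of $Z$.  Let ${\cal X}_K$ be
the family of all sets
\[
\Theta(Z_1,q_1)\cup\cdots\cup\Theta(Z_r,q_r)
\qquad\mbox{with } r\ge0 \mbox{ and } |Z_1|+\cdots+|Z_r|\le K .
\]
It has at most $(4n)^{K+1}$ members and can be listed in time
$n^{O(K)}$.

Let $I$ be a maximal stable set of $G$.  The \emph{cost} $c(X)$ of a
set $X\subseteq V(G)\setminus I$ is the least $K$ such that some member
of ${\cal X}_K$ includes $X$ and is disjoint from $I$.  A bound on
$c(X)$ always includes the assertion that $X\cap I=\emptyset$.  The
cost is monotone and subadditive.  For $S\subseteq I$ we have
$c(N(S))\le|S|$; in particular $c(\{v\})\le1$ for all $v\notin I$.

A \emph{region} is a non-empty connected set $C$ with
$N(C)\cap I=\emptyset$.  If $C$ is a region and $X\cap I=\emptyset$,
then the components of $C\setminus X$ are regions.  A
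\emph{$K$-refuge} is a non-empty family ${\cal R}$ of regions such
that:
\begin{itemize}
\item[(R1)] every member of ${\cal R}$ has at least two vertices;
\item[(R2)] every region that includes a member of ${\cal R}$ is in
${\cal R}$;
\item[(R3)] if $C\in{\cal R}$, $c(N(C))\le K$ and $c(X)\le K$, then
some component of $C\setminus X$ is in ${\cal R}$.
\end{itemize}

\begin{theorem}\label{thm:structure}
There is a positive integer $K=O(\rho)$ such that the following hold
for every $G$ as above and every maximal stable set $I$ of $G$.
\begin{itemize}
\item[(i)] There is a set $X$ with $c(X)\le K$ such that $G\setminus X$
is $(S_t,T_t)$-free.
\item[(ii)] If $G$ is $(S_t,T_t)$-free, then it has no $K$-refuge.
\end{itemize}
\end{theorem}

Section~2 proves Theorem~\ref{thm:structure}.  We first derive the
algorithm from it.

\medskip

\noindent{\it Proof of Theorem~\ref{thm:main}.}
Replace the weight $w(v_i)$ of the $i$-th vertex by
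$2^nw(v_i)+2^{i-1}$.  Now the weights are positive and distinct sets
have distinct weights.  The heaviest stable set $I$ is therefore unique
and maximal, and it is optimal for the original weights.  Moreover:
\begin{equation}\label{opt}
\mbox{For every region $C$, the heaviest stable subset of $C$ is
$I\cap C$.}
\end{equation}
Indeed, replacing $I\cap C$ by any stable subset of $C$ keeps $I$
stable.

It suffices to give a procedure that always returns a stable set, and
returns $I$ when $G$ is $(S_t,T_t)$-free.  We then run it on
$G\setminus X$ for all $X\in{\cal X}_K$ and keep the heaviest answer.
By Theorem~\ref{thm:structure}~(i), one of these graphs is
$(S_t,T_t)$-free and includes $I$.

Let ${\cal C}$ be the family of all components of the graphs
$G\setminus X$ with $X\in{\cal X}_K$.  For each $Q\in{\cal C}$ we store
a stable set $J(Q)\subseteq Q$.  Initially $J(Q)=Q$ if $|Q|=1$, and
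$J(Q)=\emptyset$ otherwise.  Let $J_X$ denote the union of the sets
$J(Q)$ over the components $Q$ of $G\setminus X$.  For
$A\subseteq V(G)$, let $\beta(A)$ be the heaviest of the stable sets
$J_X\cap A$ with $X\in{\cal X}_K$.

A \emph{round} does the following for every $Q\in{\cal C}$ and every
$X\in{\cal X}_K$, with $\beta$ computed from the values stored at the
start of the round.  Form the union of the sets $\beta(A)$ over the
components $A$ of $Q\setminus X$; if this stable set is heavier than
$J(Q)$, store it as $J(Q)$.  We perform $|{\cal C}|+1$ rounds and
return the union of the sets $\beta(A)$ over the components $A$ of $G$.
The total time is $n^{O(K)}=n^{O(\rho)}$.

Suppose that $G$ is $(S_t,T_t)$-free.  Call $Q\in{\cal C}$
\emph{correct} if it is a region and $J(Q)=I\cap Q$.  By~(\ref{opt}) a
correct set stays correct, so there is a round in which no new set
becomes correct.  Consider the start of that round.  Call a region $C$
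\emph{solved} if there is $X\in{\cal X}_K$, disjoint from $I$, such
that every component of $G\setminus X$ that meets $C$ is correct.  In
that case $J_X\cap C=I\cap C$, so by~(\ref{opt}) we have
$\beta(C)=I\cap C$ from then on.  We claim that:
\begin{equation}\label{solved}
\mbox{Every region is solved.}
\end{equation}
Proof: By Theorem~\ref{thm:structure}~(ii), it is enough to check
(R1)--(R3) for the family of unsolved regions.  Since $I$ is maximal, a
region with one vertex is $\{a\}$ for some $a\in I$, and $X=N(a)$ shows
that it is solved.  A region included in a solved region is solved.
This gives (R1) and (R2).

For (R3), let $C$ be a region, let $c(N(C))\le K$ and $c(X)\le K$, and
suppose that all components of $C\setminus X$ are solved.  Take
$X_1,X_2\in{\cal X}_K$, disjoint from $I$, with $N(C)\subseteq X_1$ and
$X\subseteq X_2$.  Let $Q$ be a component of $G\setminus X_1$ that
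meets $C$.  Then $Q$ is a region and $Q\subseteq C$.  Each component
$A$ of $Q\setminus X_2$ is a region inside a component of
$C\setminus X$, so $\beta(A)=I\cap A$.  Hence $Q$ is correct at the end
of the round, and therefore also at its start.  So $X_1$ shows that $C$
is solved.  Thus (\ref{solved}) holds.

\medskip

The components of $G$ are regions, so the procedure returns $I$.  \qed

\section{Proofs}

Throughout this section $I$ is a maximal stable set of $G$.

A set system \emph{shatters} a set $A$ if every subset of $A$ is the
intersection of $A$ with a member of the system.  Its
\emph{VC-dimension} is the largest size of a shattered set.  We use
three standard facts on a finite system of VC-dimension $d$; see
\cite{VC} and \cite[Chapter~10]{Mat}.
\begin{itemize}
\item The dual system has VC-dimension less than $2^{d+1}$.
\item The unions of at most $s$ members form a system whose
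VC-dimension is bounded in terms of $d$ and $s$.
\item For every probability distribution on the ground set and every
$\delta>0$, there is a sequence of points, of length bounded in terms
of $d$ and $\delta$, in which the frequency of each member is within
$\delta$ of its probability.
\end{itemize}
The first two lemmas follow an idea of Bousquet, Lagoutte and
Thomass\'e \cite{BLT}, who combined duality with VC-dimension to
separate cliques from stable sets when a split graph is excluded.

\begin{lemma}\label{lem:vc}
In case (a), the system $\{N[v]\cap I\mid v\in V(G)\}$ has
VC-dimension $O(1)$.
\end{lemma}
\begin{proof}
Let $h=\max(|V(F)|,|V(H)|)$.  By Ramsey's theorem there is $p\ge2h$
such that every graph on $p$ vertices has a clique or a stable set of
size $h$.  Suppose that a set $A\subseteq I$ of size $2^p$ is
shattered, and label its vertices with the subsets of $\{1,\ldots,p\}$.
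For each $i$ choose $v_i$ such that $N[v_i]\cap A$ consists of the
vertices whose label contains $i$.  The $v_i$ are distinct and lie
outside $I$.  We may assume that $\{v_1,\ldots,v_h\}$ is a clique or a
stable set.  Each subset of this set is the neighborhood in it of
$2^{p-h}\ge h$ vertices of $A$.  So $G$ contains all split graphs or
all bipartite graphs on at most $h$ vertices.  Hence it contains $H$ or
$F$, a contradiction.  \qed
\end{proof}

A random set $Q$ of vertices is \emph{$\eps$-light} if every vertex of
$I$ touches $Q$ with probability at most $\eps$.  A mixture of
$\eps$-light distributions is $\eps$-light.  We regard a random vertex
as a random set of size one.

\begin{lemma}\label{lem:light}
Fix $s$ and $\eps\in(0,1)$.  Every family ${\cal F}$ of sets of at most
$s$ vertices satisfies one of the following.
\begin{itemize}
\item[(i)] Some $S\subseteq I$ with $|S|=O(\rho)$ touches every member
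of ${\cal F}$.
\item[(ii)] There is an $\eps$-light random member of ${\cal F}$, which
in case (a) takes $O(1)$ values.
\end{itemize}
\end{lemma}
\begin{proof}
We may assume that ${\cal F}$ is non-empty.  In case (a), the system
$\{N[Q]\cap I\mid Q\in{\cal F}\}$ and its dual have VC-dimension
$O(1)$, by Lemma~\ref{lem:vc} and the first two facts above.  By the
minimax theorem, either ${\cal F}$ has an $\eps/2$-light random member,
or some random vertex of $I$ touches each member of ${\cal F}$ with
probability at least $\eps/2$.

In the first situation (ii) holds; in case (a) we bound the number of
values by applying the third fact to the dual system with
$\delta=\eps/4$.  In the second situation (i) holds.  In case (a) this
is the third fact with $\delta=\eps/4$.  In case (b) we have
$|{\cal F}|\le(n+1)^s$, so $O(\log n)$ independent samples of the
random vertex touch all members with positive probability.  \qed
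\end{proof}

\begin{lemma}\label{lem:heavy}
Fix $s$ and $\eps\in(0,1)$.  Let $Q$ be an $\eps$-light random set of
at most $s$ vertices, which in case (a) takes $O(1)$ values.  Then the
set
\[
\hv(Q)=\{v\in V(G)\mid \Pr(v \mbox{ touches } Q)>3s\eps\}
\]
has cost $O(\rho)$.
\end{lemma}
\begin{proof}
Give each vertex $z$ the mass $\lambda(z)=\Pr(z\in Q)/(s\eps)$.  The
total mass $\Lambda$ is at most $1/\eps$, and $\lambda(N(a))\le1$ for
all $a\in I$.  Every vertex $v$ lies in $N[a]$ for some $a\in I$, so
$\Pr(v\in Q)\le\eps$.  Hence $\lambda(N(v))>2$ for all $v\in\hv(Q)$.
We may assume that $\hv(Q)\neq\emptyset$, and so $\Lambda>2$.

In case (a) the support of $\lambda$ has $O(1)$ vertices.  The sets
$\Theta(Z,|Z|)$, over all subsets $Z$ of the support with
$\lambda(Z)>2$, cover $\hv(Q)$ and avoid $I$.

In case (b) let $Z$ consist of $r$ independent samples from
$\lambda/\Lambda$.  By Hoeffding's inequality, with probability at
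least $1-2ne^{-r\eps^2/2}$, for every vertex $v$ the number of terms of
$Z$ adjacent to $v$ differs from $r\lambda(N(v))/\Lambda$ by less than
$r/(2\Lambda)$.  So such a sequence exists with $r=O(\log n)$.  Then
$\Theta(Z,\lceil 3r/(2\Lambda)\rceil)$ includes $\hv(Q)$ and avoids
$I$.  \qed
\end{proof}

In case (a), every random set below is built from a bounded number of
outcomes of Lemma~\ref{lem:light}~(ii), so it takes $O(1)$ values, as
Lemma~\ref{lem:heavy} requires.  We will use the following union bound.
If a random set $Q'$ of at most $s$ vertices is independent of $Q$ and
always avoids $\hv(Q)$, then
\begin{equation}\label{touch}
\Pr(Q' \mbox{ touches } Q)\le 3s^2\eps .
\end{equation}

The next two arguments are analogues of lemmas of Hajebi and Spirkl
\cite{HS} on $K_{s,s}$-free graphs, with cost in place of stability
number.  Those lemmas are applied to MWSS in \cite{CR}, where
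disconnected graphs $F$ and long paths are treated as they are here.

\medskip

\noindent{\it Proof of Theorem~\ref{thm:structure}~(i).}
Let ${\cal F}$ be the family of sets that induce $S_t$ or $T_t$.  By
the choice of $t$, among any $2t$ members of ${\cal F}$ some two touch.
Put $s=3t+3$ and $\eps=1/(6s^2t^2)$.  For $i=1,\ldots,2t$ in turn,
apply Lemma~\ref{lem:light} to the members of ${\cal F}$ that avoid
$X_i=\bigcup_{j<i}\hv(Q_j)$.  If outcome (ii) holds, let $Q_i$ be the
resulting random member, drawn independently of the earlier ones.

This cannot succeed $2t$ times, since by~(\ref{touch}), with positive
probability no two of the $Q_i$ would touch.  So at some step outcome
(i) gives a set $S$.  A connected set of at least two vertices that
touches $S$ meets $N(S)$.  Hence $X_i\cup N(S)$ meets every member of
${\cal F}$, and its cost is $O(\rho)$.  \qed

\begin{lemma}\label{lem:cut}
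There is $k_1=O(\rho)$ with the following property.  Suppose that $G$
is $S_t$-free.  Let $C$ be a region and let $B\subseteq N(C)$ satisfy
$c(B)>k_1$.  Then there is a set $X$ with $c(X)\le k_1$ such that
$B\not\subseteq N(A)$ for every component $A$ of $C\setminus X$ with
$|A|\ge2$.
\end{lemma}
\begin{proof}
Suppose that there is no such $X$.  Put $s=t$ and
$\eps=1/(3t^2(6t+1)^2)$.  Let $\Gamma$ be a copy of the tree $S_t$,
with its edges directed away from the center.  We will choose a random
vertex of $B$ for each node of $\Gamma$, and a random path in $C$ for
each edge.

Treat the nodes $u$ of $\Gamma$ one by one.  Apply
Lemma~\ref{lem:light} to the vertices of $B$ that lie outside the sets
$\hv(y_v)$ of the earlier nodes $v$.  Outcome (i) would cover $B$ by
those sets and $N(S)$, giving $c(B)=O(\rho)$; we take $k_1$ large
enough to exclude this.  So we obtain an $\eps$-light random vertex
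$y_u$, which we draw independently of the earlier ones.  Let
$X_0=\bigcup_u\hv(y_u)$.

For $y,y'\in B$, a \emph{$(y,y')$-arm} is an induced path
$q_1$-$\cdots$-$q_r$ in $C$, with $1\le r\le t$, such that $q_1$ is the
only neighbor of $y$ on the path and, if $r<t$, then $q_r$ is the only
neighbor of $y'$ on the path.  If $A\subseteq C$ is connected and
$y,y'\in N(A)$, then $A$ includes a $(y,y')$-arm: take a shortest path
in $A$ from $N(y)$ to $N(y')$, and keep only its first $t$ vertices if
it is longer.

Now treat the edges $e=uu'$ of $\Gamma$ one by one.  We define a random
$(y_u,y_{u'})$-arm $Q_e$ that is $\eps$-light conditionally on the
values of all the $y_v$.  Fix a possible value $(y,y')$ of
$(y_u,y_{u'})$.  For each earlier edge $f$, let $Q'_f$ be $Q_f$
conditioned on this value; it is $\eps$-light.  The set
$X'=X_0\cup\bigcup_f\hv(Q'_f)$ has cost $O(\rho)$.  Apply
Lemma~\ref{lem:light} to the $(y,y')$-arms that avoid $X'$.

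Suppose that outcome (i) gives a set $S$, and let $X=X'\cup N(S)$.  A
component $A$ of $C\setminus X$ with $|A|\ge2$ does not touch $S$.  So
it includes no $(y,y')$-arm, and one of $y,y'$ is not in $N(A)$.  As
$c(X)=O(\rho)$, this contradicts our assumption when $k_1$ is large
enough.  Hence outcome (ii) holds.  Whenever $(y_u,y_{u'})=(y,y')$, we
draw $Q_e$ from the resulting distribution, using fresh randomness.
We claim that:
\begin{equation}\label{apart}
\begin{minipage}{0.85\linewidth}
With positive probability, no two of the $y_u$ touch, no two of the
$Q_e$ touch, and $Q_e$ touches $y_v$ only if $v$ is an end of $e$.
\end{minipage}
\end{equation}
Proof: There are fewer than $(6t+1)^2$ pairs to consider, so it is
enough to see that (\ref{touch}) applies to each.  For two nodes, the
later vertex avoids the set $\hv$ of the earlier one and is independent
of it.  If $v$ is not an end of $e$, then $Q_e$ is independent of $y_v$
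and avoids $\hv(y_v)$.  If $f$ precedes $e=uu'$, then conditionally on
$(y_u,y_{u'})$ the arms $Q_e$ and $Q_f$ are independent, and $Q_e$
avoids $\hv(Q'_f)$.  Thus (\ref{apart}) holds.

\medskip

Fix an outcome as in (\ref{apart}).  For each branch
$u_0$-$u_1$-$\cdots$-$u_t$ of $\Gamma$, where $u_0$ is the center,
follow
\[
y_{u_0},\ Q_{u_0u_1},\ y_{u_1},\ Q_{u_1u_2},\ \ldots,\ y_{u_t},
\]
stopping at the end of the first arm with $t$ vertices if there is one.
This is an induced path with at least $t$ vertices besides $y_{u_0}$.
With $y_{u_0}$ removed, no two of the three paths touch.  So $G$
contains $S_t$, a contradiction.  \qed
\end{proof}

Put $D_0=V(G)$.  Given regions $D_1\supseteq\cdots\supseteq D_j$, let
$B_i=N(D_i)\cap D_{i-1}$.  By considering the first set of the sequence
that omits a given vertex, we see that
\begin{equation}\label{boundary}
N(D_j)\cap D_{i-1}\subseteq B_i\cup\cdots\cup B_j
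\qquad (1\le i\le j).
\end{equation}
The sequence is a \emph{chain of length $j$} if for each $i$ with
$1\le i<j$ there is a set $R_i\subseteq D_i\cup B_i$ such that:
\begin{itemize}
\item $R_i$ does not touch $D_{i+1}$;
\item every component of $R_i$ meets $B_i$;
\item every vertex of $B_{i+1}$ has a neighbor in $R_i$.
\end{itemize}
Let $m=24(t+1)+3$ and $\ell=m(t+1)$.

\begin{lemma}\label{lem:chain}
There is $k_2=O(\rho)$ such that, if $G$ is $(S_t,T_t)$-free, then
every chain of length $\ell$ has an index $i$ with
$c(B_i\cap N(D_\ell))\le k_2$.
\end{lemma}
\begin{proof}
We first show that:
\begin{equation}\label{tail}
\begin{minipage}{0.85\linewidth}
Every $x\in B_i$ starts an induced path
$x$-$L_{i-1}$-$\cdots$-$L_1$, where each $L_h$ is a non-empty path in
$R_h$.
\end{minipage}
\end{equation}
Proof: This is trivial for $i=1$.  Let $x\in B_{i+1}$, and take a
shortest path from $x$ to $B_i$ whose other vertices lie in $R_i$.  Let
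$b\in B_i$ be its end; all its other vertices are in $D_i$.  By
induction $b$ starts a path as in (\ref{tail}).  The rest of that path
lies in $R_1\cup\cdots\cup R_{i-1}$, which does not touch $D_i$.  So
the two paths together form an induced path.  Thus (\ref{tail}) holds.

\medskip

Put $E_h=D_{h(t+1)}$ for $0\le h\le m$, and
$Y_h=B_{h(t+1)}\cap N(D_\ell)$ for $1\le h\le m$.  For each $x\in Y_h$
fix a path as in (\ref{tail}), and let $W(x)$ consist of the $t$
vertices that follow $x$ on it.  Call $\{x\}\cup W(x)$ the \emph{leg}
of $x$.  With $i=h(t+1)$ we have
$W(x)\subseteq R_{i-t}\cup\cdots\cup R_{i-1}$, and each $R_g$ lies in
$D_{g-1}$.  Therefore:
\begin{equation}\label{layers}
\mbox{For $x\in Y_h$, the leg of $x$ lies in $E_{h-1}$, and $W(x)$ does
not touch $E_h$.}
\end{equation}
Since $N(E_{h-1})$ avoids $I$, a vertex of $I$ that touches $W(x)$ lies
in $E_{h-1}\setminus E_h$.  So each vertex of $I$ touches sets $W(x)$
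with $x\in Y_h$ for at most one value of $h$.

Suppose that $c(Y_h)>k_2$ for all $h$.  We define independent
$1/m$-light random vertices $x_h\in Y_h$ for $h=m,m-1,\ldots,1$.  Given
the distributions of $x_{h+1},\ldots,x_m$, define a random set $Q_h$ as
follows: choose $g$ uniformly in $\{1,\ldots,m\}$, and take the leg of
$x_g$ if $g>h$ and the empty set otherwise.  A vertex of $I$ touches
the first vertex of this leg with probability at most $1/m$, and, by
the preceding paragraph, the rest of it with probability at most $1/m$.
So $Q_h$ is $2/m$-light.  Define $\hv(Q_h)$ with $s=t+1$ and
$\eps=2/m$.  Apply Lemma~\ref{lem:light}, with $1/m$ in place of
$\eps$, to the vertices of $Y_h\setminus\hv(Q_h)$.  Outcome (i) gives
$c(Y_h)=O(\rho)$, which we exclude by the choice of $k_2$.  Outcome
(ii) gives $x_h$.

For $h<g$, by~(\ref{layers}), the legs of $x_h$ and $x_g$ touch only if
$x_h$ itself touches the leg of $x_g$.  Since $x_h\notin\hv(Q_h)$, for
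each $h$ the expected number of such $g$ is at most $6(t+1)$.  So in
some outcome at most $6(t+1)m<m(m-2)/4$ pairs of legs touch.  By
Mantel's theorem, a graph on $m$ vertices with fewer than $m(m-2)/4$
edges has a stable set of size three.  Hence there are three legs no
two of which touch.  Let $z_1,z_2,z_3$ be their first vertices.  Each
$z_i$ is in $N(D_\ell)$, and no $W(z_i)$ touches $D_\ell$.

Let $P$ be a shortest path from $z_1$ to $z_2$ with interior in
$D_\ell$.  Let $P'$ be a shortest path in $D_\ell\cup\{z_3\}$ from
$z_3$ to a vertex $v$ that has a neighbor on $P$; possibly $v=z_3$.
Let $p$ and $p'$ be the first and last neighbors of $v$ on $P$.
Consider the union of $P$, $P'$ and the three legs.  If $p=p'$, it
contains $S_t$ with center $p$.  If $p$ and $p'$ are adjacent, it
contains $T_t$ with triangle $\{v,p,p'\}$.  Otherwise we remove the
vertices of $P$ strictly between $p$ and $p'$, and what remains
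contains $S_t$ with center $v$.  Each case is a contradiction.  \qed
\end{proof}

\noindent{\it Proof of Theorem~\ref{thm:structure}~(ii).}
Let $k=O(\rho)$ be a positive integer that is at least $k_1$, $k_2$ and
the bound obtained in part (i).  Put $K=2^{\ell+1}k$ and
$\kappa_j=(2^{\ell-j+1}-1)k$ for $1\le j\le\ell$.  Then
\begin{equation}\label{constants}
\kappa_j=k+\sum_{i=j+1}^{\ell}(\kappa_i+k)
\qquad\mbox{and}\qquad
\sum_{i=1}^{\ell}(\kappa_i+k)\le K .
\end{equation}
Suppose that ${\cal R}$ is a $K$-refuge.  We construct a chain
$D_1\supseteq\cdots\supseteq D_\ell$ of members of ${\cal R}$ such
that, for every $j$:
\begin{itemize}
\item[(A$_j$)] $c(B_j)\le\kappa_j+k$;
\item[(B$_j$)] every $C\in{\cal R}$ with $C\subseteq D_j$ satisfies
$c(N(C)\cap D_{j-1})>\kappa_j$.
\end{itemize}

By (R2) some component of $G$ is in ${\cal R}$, and its neighborhood is
empty.  So we can choose $D\in{\cal R}$ minimal subject to
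$c(N(D))\le\kappa_1$.  By (R1) there is a vertex $v\in D\setminus I$,
and by (R3) some component $D_1$ of $D\setminus\{v\}$ is in ${\cal R}$.
We have $B_1\subseteq N(D)\cup\{v\}$, which gives (A$_1$).  The
minimality of $D$ gives (B$_1$).

Now suppose that $D_1,\ldots,D_j$ are constructed and $j<\ell$.  Every
set $C\subseteq D_j$ satisfies
\begin{equation}\label{split}
N(C)\cap D_{j-1}=(N(C)\cap D_j)\cup(N(C)\cap B_j).
\end{equation}
Call $C\in{\cal R}$ a \emph{candidate} if $C\subseteq D_j$ and
$c(N(C)\cap D_j)\le\kappa_{j+1}$.  The set $D_j$ is a candidate.
Choose a candidate $C$ for which $|N(C)\cap B_j|$ is minimum.  By
(B$_j$) and (\ref{split}),
\[
c(N(C)\cap B_j)>\kappa_j-\kappa_{j+1}\ge k .
\]
Apply Lemma~\ref{lem:cut} to $C$ and $B=N(C)\cap B_j$, and let $X$ be
the resulting set, so $c(X)\le k$.  By~(\ref{boundary}) we have
$N(C)\subseteq B_1\cup\cdots\cup B_j\cup(N(C)\cap D_j)$, and so
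$c(N(C))\le K$ by~(\ref{constants}).  By (R3) some component $C'$ of
$C\setminus X$ is in ${\cal R}$.  By (R1) and the choice of $X$,
\begin{equation}\label{progress}
N(C')\cap B_j\subsetneq N(C)\cap B_j
\qquad\mbox{and}\qquad
c(N(C')\cap D_j)\le\kappa_{j+1}+k .
\end{equation}

We enlarge $C'$ to obtain the next region.  Let $R_j$ be the union of
those components of $(D_j\cup B_j)\setminus N[C']$ that meet $B_j$.
Let $D_{j+1}$ be the component of $D_j\setminus N[R_j]$ that includes
$C'$, and let $B_{j+1}=N(D_{j+1})\cap D_j$.  We claim that:
\begin{equation}\label{hull}
\mbox{Every vertex of $B_{j+1}$ has a neighbor in $R_j$ and lies in
$N(C')$.}
\end{equation}
Proof: Let $x\in B_{j+1}$.  Then $x\in N[R_j]$ by the definition of
$D_{j+1}$, and $x\notin R_j$ because $R_j$ does not touch $D_{j+1}$.
So $x$ is a vertex of $D_j\setminus R_j$ with a neighbor in $R_j$.  By
the definition of $R_j$ it lies in $N[C']$, and it is not in
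$C'\subseteq D_{j+1}$.  Thus (\ref{hull}) holds.

\medskip

By~(\ref{hull}) we have $N(D_{j+1})\subseteq N(D_j)\cup N(C')$.  So
$D_{j+1}$ is a region, and it is in ${\cal R}$ by (R2).  The set $R_j$
shows that $D_1,\ldots,D_{j+1}$ is a chain.  Property (A$_{j+1}$)
follows from (\ref{progress}) and (\ref{hull}).

Suppose that (B$_{j+1}$) fails for some $C''\in{\cal R}$ with
$C''\subseteq D_{j+1}$.  Then $C''$ is a candidate.  It does not touch
$R_j$, and $R_j$ includes $B_j\setminus N(C')$.  Hence
\[
N(C'')\cap B_j\subseteq N(C')\cap B_j\subsetneq N(C)\cap B_j ,
\]
contrary to the choice of $C$.  This completes the construction.

Finally, Lemma~\ref{lem:chain} gives an index $i$ with
$c(B_i\cap N(D_\ell))\le k$.  By (\ref{boundary}), the properties
(A$_j$) and (\ref{constants}),
\[
c(N(D_\ell)\cap D_{i-1})\le k+\sum_{j=i+1}^{\ell}(\kappa_j+k)
=\kappa_i .
\]
Since $D_\ell\in{\cal R}$ and $D_\ell\subseteq D_i$, this contradicts
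(B$_i$).  \qed

\section{Conclusion}

Theorem~\ref{thm:bull} determines the complexity of MWSS in
$(F,\mbox{bull})$-free graphs for every graph $F$.  The degree of our
polynomial depends on $F$ and is very large, so for $F=P_6$ the bound
$O(n^7)$ of \cite{MP6} is not improved.

We do not settle whether MWSS is polynomial in all $P_t$-free graphs.
The excluded split graph enters only through Lemma~\ref{lem:vc}.
Without it, our proofs of Lemmas~\ref{lem:light} and~\ref{lem:heavy}
use samples of logarithmic size, and this is the only source of the
logarithm in Theorem~\ref{thm:main}~(b).  The excluded line graph is
needed only for Lemma~\ref{lem:chain}.  Removing that hypothesis would
bring in the line graphs of subcubic graphs, and so would presumably
require a matching step such as the one in \cite{CR}.

\end{document}
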